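\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ques}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\bb}{b_1^{(2)}}
\newcommand{\rchi}{\overline{\chi}}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
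\DeclareMathOperator{\dv}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The Hanna Neumann inequality for treeable groups]{The sharp Hanna Neumann inequality for groups measure equivalent to free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated group that is measure equivalent to a non-abelian free group, and let $\mu(G)$ be the infimum of the positive first $L^2$-Betti numbers of its subgroups. We prove that
\[
\mu(G)\sum_{t\in U\backslash G/V}\bb(U\cap tVt^{-1})\leq \bb(U)\,\bb(V)
\]
for all subgroups $U$ and $V$ with finite first $L^2$-Betti number, and that the constant is optimal. Torsion is allowed, and no orderability, separability, hyperbolicity or Atiyah hypothesis is made. In particular, Fuchsian groups satisfy the strengthened Hanna Neumann inequality with the Hurwitz constant $42$. For torsion-free hyperbolic groups measure equivalent to free groups, the displayed inequality holds with constant $1$.
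\end{abstract}

\maketitle

\section{Introduction}

Two finitely generated subgroups of a free group have finitely generated intersection, by a theorem of Howson \cite{How}. The best bound on the rank of the intersection was predicted by Hanna Neumann \cite{HN}, and Walter Neumann \cite{WN} refined her prediction to the inequality
\begin{equation}\label{eq:SHNC}
\sum_{t\in U\backslash G/V}\rchi(U\cap V^t)\leq\rchi(U)\,\rchi(V),
\end{equation}
where $\rchi=\max\{-\chi,0\}$ and $V^t=tVt^{-1}$. This is the \emph{Strengthened Hanna Neumann Conjecture} (SHNC), proved by Friedman \cite{Fri} and by Mineyev \cite{Min}.

The problem since then has been to understand which groups $G$ satisfy \eqref{eq:SHNC}, and why. Antol\'in and Jaikin-Zapirain \cite{AJ} proved it for surface groups by means of the $L^2$-Hall property. Their method was carried over to hyperbolic limit groups by Brown and Kharlampovich \cite{BK}, and by Fisher and Morales \cite{FM} to all limit groups and to toral relatively hyperbolic graphs of free groups with cyclic edge groups. It needs a division ring containing the group algebra, separability of double cosets, and negative curvature. For rank bounds under geometric hypotheses, see also Lazarovich and Munro \cite{LM}. When $G$ has torsion, a constant must be inserted in \eqref{eq:SHNC}. Estimates for such constants were obtained by Dicks and Ivanov \cite{DI} for free products, and by Klyachko and Ponfilenko \cite{KP} for virtually free groups.

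We show that a measure-theoretic resemblance to a free group is enough, and that it gives the best constant. A countable group $G$ is \emph{treeable} if there is a $G$-invariant random tree with vertex set $G$. By work of Gaboriau and Hjorth, these are the groups that are measure equivalent to a free group \cite{Gab05,Hjo}. Examples include virtually free groups, Fuchsian groups, free products of amenable groups, elementarily free groups \cite{BTW} and groups with a planar Cayley graph \cite{CGMT}. Their subgroups need not have an Euler characteristic, so we use the first $L^2$-Betti number. It agrees with $\rchi$ on treeable groups that are virtually of finite type, since the higher $L^2$-Betti numbers vanish \cite{Gab02}. Put
\[
\mu(G)=\inf\{\bb(H) : H\leq G,\ \bb(H)>0\}.
\]

\begin{mainthm}[Theorem \ref{thm:main}]\label{A}
Let $G$ be a finitely generated non-amenable treeable group. For all subgroups $U,V\leq G$ with finite first $L^2$-Betti number,
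\[
\mu(G)\sum_{t\in U\backslash G/V}\bb(U\cap V^t)\leq\bb(U)\,\bb(V).
\]
The number $\mu(G)$ cannot be replaced by a larger one.
\end{mainthm}

Here $0\cdot\infty=0$. Optimality is seen by taking $U=V=H$. Thus the only obstruction to the SHNC in a treeable group is the obvious one, a subgroup with $0<\bb(H)<1$. For Fuchsian groups we obtain the following extension of the theorem of Antol\'in and Jaikin-Zapirain.

\begin{maincor}\label{B}
Let $G\leq\mathrm{PSL}_2(\mathbb R)$ be discrete and let $U,V\leq G$ be finitely generated. Then
\[
\sum_{t\in U\backslash G/V}\rchi(U\cap V^t)\leq 42\,\rchi(U)\,\rchi(V).
\]
The constant is optimal, even for torsion-free $U$ and $V$.
\end{maincor}

If $U=V$ is a normal closed surface subgroup of genus $g$, this reads $|G:U|\leq84(g-1)$, which is Hurwitz's bound. In the torsion-free case, integrality of $L^2$-Betti numbers removes the constant.

\begin{maincor}\label{Cc}
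Let $G$ be a finitely generated torsion-free treeable group that is hyperbolic or, more generally, satisfies the strong Atiyah conjecture. Then all finitely generated $U,V\leq G$ satisfy
\[
\sum_{t\in U\backslash G/V}\bb(U\cap V^t)\leq\bb(U)\,\bb(V).
\]
\end{maincor}

To prove Theorem \ref{A} we must turn a pair with a large intersection into a subgroup with small positive $\bb$. We first produce a random forest. The following result then converts the forest into a subgroup. We write $\cH$ for the reduced first $L^2$-homology of $G$.

\begin{mainthm}[Theorem \ref{thm:forest}]\label{D}
Let $G$ be finitely generated with an invariant random spanning tree $T$. Let $X$ be an invariant random subforest of $T$ with bounded edge lengths, no finite components, and mean degree greater than $2$. Suppose that the classes of the $\ell^2$-cycles of $X$ lie almost surely in a fixed Hilbert submodule $W\subseteq\cH$. Then $G$ has a subgroup $H$ with $0<\bb(H)\leq\dim W$.
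\end{mainthm}

Several ideas are borrowed. The use of $\ell^2$-cycles on trees is Mineyev's \cite{Min}. The use of sheaves on graphs, and of kernels of generic linear combinations of translates, is Friedman's \cite{Fri}. Section \ref{sec:subgroups} is an analytic relative of Jaikin-Zapirain's $L^2$-subgroup rigidity \cite{Jai}, and the comparison between a group and its random tree rests on Gaboriau's work \cite{Gab02}. Mineyev's argument ends with an invariant order and Friedman's with the integrality of a dimension, and neither is available here. Instead we let functions of finite energy act on the stalks of a sheaf, and we read the forest off the composition factors of this action.

\begin{rem}
We do not prove that all the groups considered in \cite{FM} are treeable; for limit groups this question is raised in \cite{BTW}. So we do not claim to recover all of \cite{FM}, or to settle the conjecture on abelian hierarchies made there. For free groups and surface groups $\mu(G)\geq1$, so Theorem \ref{A} gives a proof of the SHNC that uses neither orders nor division rings.
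\end{rem}

Theorem \ref{A} reduces the $L^2$-form of the SHNC for torsion-free treeable groups to the following question.

\begin{ques}
Can a torsion-free treeable group have $0<\bb<1$?
\end{ques}

\subsection{Organisation of the paper}
Section \ref{sec:prelim} sets up dimensions, flows and random trees. Theorem \ref{D} is proved in Section \ref{sec:subgroups}. Section \ref{sec:sheaves} extracts a forest from a system of linear relations between flows, and Section \ref{sec:weights} builds such systems from a pair of subgroups with a large intersection. Theorem \ref{A} and its corollaries are proved in Section \ref{sec:SHNC}.

\section{Preliminaries}\label{sec:prelim}

\begin{conv}
The group $G$ is finitely generated and carries a left-invariant word metric. The ball of radius $r$ has $\Delta_r$ elements. Random objects are defined on a standard probability space $\Omega$ with a free measure-preserving action of $G$, and they depend equivariantly on the sample point. We enlarge $\Omega$ whenever we need further independent choices. Statements about random objects hold almost surely.
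\end{conv}

\subsection{Dimension}
Let $H\leq G$ and let $J$ be a countable free $H$-set. An \emph{$H$-module} is an $H$-equivariant random closed subspace $K\subseteq\ell^2(J)$. If $P_K$ is the orthogonal projection onto $K$, then
\begin{equation}\label{eq:dim}
\dim_HK=\sum_{j\in H\backslash J}\E\|P_K\delta_j\|^2 .
\end{equation}
This is the von Neumann dimension over $L^\infty(\Omega)\rtimes H$. We omit $H$ when $H=G$. Maps between modules are equivariant and uniformly bounded, and $\rk A=\dim\overline{\im A}$. We use the following standard facts about modules of finite dimension (see \cite[Chapters 1, 2 and 8]{Luc} and \cite{Gab02}).

\begin{enumerate}
\item[(D1)] Only the zero module has dimension $0$, and the rank--nullity formula holds.
\item[(D2)] Let $K_1\subseteq K_2\subseteq\cdots$ and $L$ be submodules of a common module, and let $K=\overline{\bigcup K_n}$. Then $\dim K_n\to\dim K$ and $L\cap K=\overline{\bigcup(L\cap K_n)}$.
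\item[(D3)] If the spectral measures of $A_n^*A_n$ converge weakly to that of $A^*A$, for instance if $A_n\to A$ in norm, then $\rk A\leq\liminf\rk A_n$.
\item[(D4)] For a $G$-equivariant family $(K_y)_{y\in G/H}$ we have $\dim\bigoplus_yK_y=\dim_HK_H$.
\end{enumerate}

\begin{lem}\label{lem:dense}
Let $K\subseteq\ell^2(J)$ be a $G$-module, where $G\backslash J$ is finite. Let $(\lambda_x)_{x\in G}$ be an equivariant random family of continuous functionals on $K$, with no uniform bound assumed. Then the vectors $v$ with $\sum_x|\lambda_x(v)|^2<\infty$ are dense in $K$.
\end{lem}

\begin{proof}
Write $\lambda_x=c_x\lambda_x'$ with $c_x=1+\|\lambda_x\|$. The map $v\mapsto(\lambda'_x(v))_x$ is given by finitely many elements of $L^2(L^\infty(\Omega)\rtimes G)$. Both it and multiplication by $(c_x)$ are therefore affiliated operators. The domain of a composite of affiliated operators contains an increasing sequence of submodules with dense union \cite[Section 8.1]{Luc}.
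\end{proof}

\subsection{Flows}
A \emph{chain of range $r$} is an antisymmetric square-summable function $\theta\colon G\times G\to\C$ supported on pairs at distance at most $r$. It is a \emph{flow} if its divergence $\dv\theta(x)=\sum_{x'}\theta(x,x')$ vanishes. All our graphs have their vertices in $G$. For a graph $X$ whose edges have bounded length, $\Fl(X)$ is the space of flows supported on its edges.

Put $df(x,x')=f(x')-f(x)$ and $\langle\theta,df\rangle=\frac12\sum\theta(x,x')\,df(x,x')$. A function $f\colon G\to\C$ is \emph{Dirichlet} if $df$ is square-summable on the Cayley graph, and hence on the pairs at distance at most $r$, for every $r$. Note that $\langle\theta,df\rangle=0$ if $\theta\in\Fl(X)$ and $f$ differs on $X$ from a constant by a square-summable function.

Let $\cH$ be the space of flows on the Cayley graph that are orthogonal to all finite cycles. It is not random, and $\dim\cH=\bb(G)<\infty$. For each flow $\theta$ there is a unique $[\theta]\in\cH$ having the same pairings as $\theta$ with all Dirichlet functions. It is obtained by replacing edges equivariantly with paths in the Cayley graph and then projecting. This recipe defines a bounded equivariant map on all chains of a given range.

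Let $X$ be an $H$-invariant random graph with bounded edge lengths, such that $\sum_{x\in H\backslash G}\mathbb P(x\in X)<\infty$. Its \emph{excess} is its density of edges minus its density of vertices:
\[
\ex_H(X)=\sum_{x\in H\backslash G}\E\big[(\tfrac12\deg_X(x)-1)\mathbf 1_{x\in X}\big].
\]
Applying (D1) to the divergence gives
\begin{equation}\label{eq:ex}
\ex_H(X)\leq\dim_H\Fl(X),\quad\text{with equality if $X$ has no finite components.}
\end{equation}

\subsection{Treeable groups}
From now on $G$ is treeable, and $T$ is an invariant random tree with vertex set $G$. For $A\subseteq G$, let $N_r(A)$ be the graph on the $r$-neighbourhood of $A$ in which vertices at distance at most $r$ are adjacent. Put $T_r(A)=T\cap N_r(A)$. For a left coset $y$ of a subgroup, let $B(y)\subseteq\cH$ be the closure of $\bigcup_r[\Fl(N_r(y))]$. This subspace does not depend on $T$.

\begin{lem}\label{lem:tree}
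Let $H\leq G$.
\begin{enumerate}
\item $\dim_H\Fl(T_r(H))$ increases to $\bb(H)$ as $r\to\infty$.
\item $\bigcup_r[\Fl(T_r(y))]$ is dense in $B(y)$ for each $y\in G/H$.
\item The map $\theta\mapsto[\theta]$ is injective on $\Fl(T_r(G))$.
\end{enumerate}
\end{lem}

\begin{proof}
The tree $T$ is a contractible complex over the orbit relation of $H$ on $\Omega$, exhausted by the uniformly locally bounded subcomplexes $T_r(H)$. So (1) is Gaboriau's theorem that any such complex computes the $L^2$-Betti numbers of $H$ \cite[Th\'eor\`eme 3.13 and Corollaire 3.16]{Gab02}.

Fix $r$. Call an edge of $N_r(H)$ \emph{$R$-short} if the path in $T$ between its endpoints has at most $R$ edges and lies in $T_R(H)$. Replacing each edge by this path defines a bounded map $\pi_R$ on the chains supported on $R$-short edges. It preserves divergences and pairings with Dirichlet functions. The $H$-density of the other edges tends to $0$ as $R\to\infty$. Hence the flows supported on $R$-short edges, for some $R$, are dense in $\Fl(N_r(H))$. This gives (2).

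For (3), take $H=G$ and let $L$ be the kernel. Its elements annihilate every square-summable gradient on $N_r(G)$, so they lie in the closed span of the finite cycles. Let $Z_R$ be the closed span of the finite cycles made of $R$-short edges. For $R\geq r$, the map $\pi_R$ kills $Z_R$ and fixes $L$, so $L\cap Z_R=0$. By (D2), $L=0$.
\end{proof}

\section{From random forests to subgroups}\label{sec:subgroups}

Fix a non-random $G$-invariant closed subspace $W\subseteq\cH$. Let $\cA$ be the space of Dirichlet functions that annihilate $W$. It is a separable Hilbert space with squared norm $|f(1)|^2+\|df\|^2$, and $G$ acts on it and on its dual $\cA^*$.

We recall some potential theory \cite{ALP}, \cite[Chapter 9]{LP}. A locally finite tree that carries a non-zero flow is transient. On a transient tree $\Gamma$, a function $f$ of finite energy converges along almost every trajectory of the simple random walk. The limit is a constant if and only if $df$ annihilates $\Fl(\Gamma)$. In that case it equals $f(x)+\langle\iota_x,df\rangle$, where $\iota_x$ is the unit current from $x$ to infinity.

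\begin{defn}
A transient tree $\Gamma$ with bounded edge lengths is \emph{collapsed} if $[\Fl(\Gamma)]\subseteq W$. Its \emph{label} $\omega_\Gamma\in\cA^*$ sends $f$ to its limit along the random walk on $\Gamma$.
\end{defn}

\begin{lem}\label{lem:sep}
Let $(\Gamma_i)$ be a countable family of collapsed trees in $N_r(G)$, with each vertex in boundedly many of them. Let $\theta_i\in\Fl(\Gamma_i)$ satisfy $\sum\|\theta_i\|^2<\infty$ and $\sum[\theta_i]=0$. Then, for each $\omega\in\cA^*$, the sum of the $[\theta_i]$ with $\omega_{\Gamma_i}=\omega$ is zero.
\end{lem}

\begin{proof}
Let $F$ be a bounded Dirichlet function. The numbers $\langle\theta_i,dF\rangle$ are absolutely summable, by Cauchy--Schwarz. Take $f_1,\dots,f_k\in\cA$ and a bounded Lipschitz function $\phi$ on $\C^k$, and put
\[
g=\phi(f_1,\dots,f_k),\qquad c_i=\phi(\omega_{\Gamma_i}(f_1),\dots,\omega_{\Gamma_i}(f_k)).
\]
The function $(g-c_i)F$ is Dirichlet and tends to $0$ along the random walk on $\Gamma_i$, so it annihilates $\theta_i$. Therefore
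\[
0=\sum_i\langle\theta_i,d(gF)\rangle=\sum_ic_i\langle\theta_i,dF\rangle .
\]
As $\phi$ and the $f_j$ are arbitrary, the finite measure $\sum_i\langle\theta_i,dF\rangle\delta_{\omega_{\Gamma_i}}$ on $\cA^*$ is zero. This proves the lemma, because bounded functions are dense among Dirichlet functions.
\end{proof}

\begin{thm}\label{thm:forest}
Let $X\subseteq T_r(G)$ be an invariant random subgraph without finite components, such that $\ex(X)>0$ and $[\Fl(X)]\subseteq W$. Then there is $H\leq G$ with $0<\bb(H)\leq\dim W$.
\end{thm}

\begin{proof}
Each component of $X$ that carries a non-zero flow is collapsed. If $x$ lies in such a component, write $\ell(x)$ for its label.

\begin{claim}
There is $\omega\in\cA^*$ with $\mathbb P(\ell(1)=\omega)>0$.
\end{claim}

\begin{proof}
Suppose not, and take independent copies $(T^1,X^1),\dots,(T^n,X^n)$ of $(T,X)$. Then no label occurs in two different copies. By Lemma \ref{lem:sep} and Lemma \ref{lem:tree}(3), the map $\bigoplus_i\Fl(X^i)\to W$ is injective. So $n\ex(X)\leq\dim W$ for every $n$, which is absurd.
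\renewcommand{\qedsymbol}{$\diamond$}
\end{proof}

Let $H$ be the stabiliser of $\omega$, and let $X_\omega$ be the subgraph of $X$ on which $\ell=\omega$. It is $H$-invariant, and
\[
\sum_{x\in H\backslash G}\mathbb P(x\in X_\omega)=\sum_{x\in H\backslash G}\mathbb P(\ell(1)=x^{-1}\omega)\leq1 .
\]
It has no finite components and carries a non-zero flow with positive probability, so $\ex_H(X_\omega)>0$. By dominated convergence, $\ex_H(X_\omega\cap T_R(H))>0$ for large $R$. Hence $\bb(H)>0$, by \eqref{eq:ex} and Lemma \ref{lem:tree}(1).

For the upper bound, note that $f(x)-(x\omega)(f)$ is an equivariant family of continuous functionals of $df$. By Lemma \ref{lem:dense}, it is square-summable in $x$ for a dense set of $f\in\cA$. For these $f$, the function $f-(g\omega)(f)$ is square-summable on $gH$, and hence on $N_R(gH)$. It follows that every transient component of $T_R(gH)$ is collapsed and has label $g\omega$. Different cosets have different labels. So Lemma \ref{lem:sep} and Lemma \ref{lem:tree}(3) show that
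\[
\bigoplus_{y\in G/H}\Fl(T_R(y))\longrightarrow W
\]
is injective. Letting $R\to\infty$ and using (D4), we obtain $\bb(H)\leq\dim W$.
\end{proof}

\section{Sheaves on forests}\label{sec:sheaves}

Let $I$ be a countable $G$-set. Let $(Y_i)_{i\in I}$ be an equivariant random family of subgraphs of $T_r(G)$, with union $Y$. We call the family \emph{convex} if each $Y_i$ meets each component of $Y$ in a connected or empty subgraph.

\begin{prop}\label{prop:sheaf}
Suppose that $(Y_i)$ is convex and that each vertex lies in at most $N$ of the $Y_i$. Let $m\colon I\to\C^p$ be a bounded equivariant random function, and put
\[
K=\Big\{\theta\in\bigoplus_{i\in I}\Fl(Y_i):\ \sum_i\theta_i(e)\,m(i)=0\text{ for every edge }e\Big\}.
\]
Let $L\subseteq\Fl(Y)$ be the closed span of all the coordinates $\theta_i$ of all $\theta\in K$. Then there is an invariant random subgraph $X\subseteq Y$ without finite components such that
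\[
\Fl(X)\subseteq L\qquad\text{and}\qquad\ex(X)\geq\frac1{4\Delta_r}\Big(\frac{\dim K}{N}\Big)^2 .
\]
\end{prop}

\begin{proof}
An oriented edge $e$ of $Y$ runs from $e^-$ to $e^+$. Let $A_e$ be the component of $Y\smallsetminus e$ that contains $e^+$. We regard elements of $K$ as flows with values in $\C^I$. The restriction of an element of $K$ to a component of $Y$ again lies in $K$.

\setcounter{step}{0}
\begin{step}[The sheaf]
Put
\[
\cF_e=\{\theta(e):\theta\in K\},\qquad \cF_v=\sum_{e^-=v}\cF_e .
\]
These spaces have dimension at most $N$. Let $C_1$ be the module of square-summable antisymmetric functions $\psi$ on oriented edges with $\psi(e)\in\cF_e$. Let $C_0=\bigoplus_v\cF_v$. Then $K$ is the kernel of $\dv\colon C_1\to C_0$.

This map has dense image. Indeed, if $\varphi\in C_0$ is orthogonal to the image, then $\varphi(e^+)-\varphi(e^-)\perp\cF_e$ for all $e$. Each $\theta\in K$ is orthogonal to the gradient of the square-summable function $\varphi\mathbf 1_{A_e}$, and the only edge that contributes to this inner product is $e$. So $\varphi(e^+)\perp\theta(e)$ for all $\theta$ and $e$, and $\varphi=0$. Consequently
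\begin{equation}\label{eq:euler}
\dim K=\dim C_1-\dim C_0 .
\end{equation}

Now let $C_1'$ be the module of square-summable antisymmetric $\psi=(\psi_i)$ such that $\psi_i$ is supported on $Y_i$, $\sum_i\psi_i(e)m(i)=0$ for all $e$, and $\dv\psi\in C_0$. It contains $C_1$, and the kernel of $\dv$ on it is again $K$. By \eqref{eq:euler}, $\dim C_1'\leq\dim C_1$. Hence
\begin{equation}\label{eq:sat}
C_1'=C_1 .
\end{equation}
\end{step}

\begin{step}[Functions act on the sheaf]
Let $\mathcal B$ be the space of functions $f$ on the vertices of $Y$ such that $df$ is square-summable on $Y$ and annihilates $L$. As $Y$ is a forest, these gradients form the whole annihilator of $L$ among chains on $Y$. For $f\in\mathcal B$ and $\theta\in K$ define
\[
(f\theta)_i(e)=\langle\theta_i,d(f\mathbf 1_{A_e})\rangle=f(e^+)\theta_i(e)+\langle\theta_i|_{A_e},df\rangle .
\]
This has the following properties.
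\begin{itemize}
\item It is antisymmetric in $e$, because $df$ annihilates the restriction of $\theta_i$ to the component of $Y$ containing $e$.
\item It has zero divergence at $v$. Indeed, the sets $A_e$ with $e^-=v$ partition the component of $v$ with $v$ removed, and $\theta_i$ annihilates $d\delta_v$.
\item It vanishes if $e\notin Y_i$. For then, by convexity, $\theta_i|_{A_e}$ is either zero or the restriction of $\theta_i$ to a whole component of $Y$.
\item It satisfies $\sum_i(f\theta)_i(e)m(i)=0$.
\item If $\theta(e)=0$, then $\theta|_{A_e}\in K$, and so $(f\theta)(e)=0$.
\end{itemize}
By the last point, $(f\theta)(e)=\rho_e(f)\theta(e)$ for a linear map $\rho_e(f)$ defined on $\cF_e$. It does not depend on the orientation of $e$.

We claim that $\rho_e(f)$ maps $\cF_e$ to itself. The matrix $\rho_e(f)-f(e^+)$ has bounded size and is a continuous linear function of $df$. By Lemma \ref{lem:dense} we may therefore assume that $\sum_e\|\rho_e(f)-f(e^+)\|^2<\infty$. Then
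\[
\psi(e)=(f\theta)(e)-\tfrac12\big(f(e^-)+f(e^+)\big)\theta(e)
\]
is square-summable. Its divergence at $v$ is a linear combination of the vectors $\theta(e)$ with $e^-=v$. So $\psi\in C_1'$, and the claim follows from \eqref{eq:sat}.

Suppose next that $\sum_{e^-=v}c_e=0$ with $c_e\in\cF_e$. Choose $\theta^e\in K$ with $\theta^e(e)=c_e$. The restrictions of the $\theta^e$ to $e\cup A_e$ fit together to an element $\theta\in K$. Since $f\theta$ has zero divergence, $\sum\rho_e(f)c_e=0$. Thus the maps $\rho_e(f)$ with $e^-=v$ extend to a single endomorphism $\rho_v(f)$ of $\cF_v$.

In this way $\cF_v$ becomes a finite-dimensional representation of the tensor algebra of $\mathcal B$, with subrepresentations $\cF_e$. Moreover, $\rho_v(f)-f(v)$ is a continuous linear function of $df$.
\end{step}

\begin{step}[Composition factors]
Let $\sigma$ be an isomorphism class of finite-dimensional irreducible representations of this algebra, and let $j\geq1$. Let $X_{\sigma,j}$ consist of the vertices and edges $x$ for which $\sigma$ occurs at least $j$ times as a composition factor of $\cF_x$. This is a subgraph of $Y$, and
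\begin{equation}\label{eq:weights}
\dim_\C\cF_x=\sum_{\sigma,j}\dim_\C\sigma\cdot\mathbf 1_{x\in X_{\sigma,j}} .
\end{equation}
The weighted collection of these subgraphs is equivariant. It is measurable because composition factors are determined by traces.

We claim that $\Fl(X_{\sigma,j})\subseteq L$. Let $\omega_\sigma(f)$ be the mean of the eigenvalues of $f$ on $\sigma$. For $v\in X_{\sigma,j}$ we have
\[
|f(v)-\omega_\sigma(f)|\leq\|\rho_v(f)-f(v)\| .
\]
By Lemma \ref{lem:dense}, the right-hand side is square-summable for a dense set of gradients $df$. These gradients annihilate $\Fl(X_{\sigma,j})$. Hence so does the whole annihilator of $L$, and the claim follows.
\end{step}

\begin{step}[Sampling]
Put $\kappa=\dim K/N$ and $s=\kappa/(2\Delta_r)\leq1$. Select each component of each $X_{\sigma,j}$ independently, with probability $s\dim_\C\sigma/N$. By \eqref{eq:euler} and \eqref{eq:weights}, the disjoint union of the selected trees has excess $s\kappa$.

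The expected number of ordered pairs of distinct selected trees through a given vertex is at most $s^2$. From each selected tree, delete the vertices that lie in another one, together with their edges. This lowers the excess by at most $\Delta_rs^2$, and what remains is a subgraph of $Y$. Finally discard its finite components, which can only raise the excess. The result $X$ satisfies $\ex(X)\geq s\kappa-\Delta_rs^2=\kappa^2/(4\Delta_r)$. Each of its components lies in some $X_{\sigma,j}$, so $\Fl(X)\subseteq L$.\qedhere
\end{step}
\end{proof}

The family $(T_r(y))_{y\in G/V}$ is usually not convex. We can make it so at a small cost.

\begin{lem}\label{lem:convex}
Let $V\leq G$ with $b=\bb(V)<\infty$, and let $\delta>0$. There are $r$ and a convex equivariant random family $Y_y\subseteq T_r(y)$, $y\in G/V$, with $\dim\bigoplus_y\Fl(Y_y)\geq b-\delta$.
\end{lem}

\begin{proof}
Choose $r_0$ with $\dim_V\Fl(T_{r_0}(V))\geq b-\delta/2$, and put $\varepsilon=\delta/(2\Delta_{r_0})$. Choose $r\geq r_0$ with $\dim_V\Fl(T_r(V))\geq b-\varepsilon$. Let $Y_y'$ be the union of the infinite components of $T_r(y)$, so that $\ex_V(Y_V')\geq b-\varepsilon$.

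If $Y_y'$ is empty, put $S_y=\varnothing$. Otherwise let each vertex outside $Y'_y$ choose, by an equivariant rule, an edge of $T$ that leads closer to $Y_y'$ in $T$. Let $S_y$ be the set of edges of $T$ that are neither chosen nor in $Y_y'$. Different components of $Y_y'$ then lie in different components of $T\smallsetminus S_y$.

The $V$-density of $S_V$ is at most $\varepsilon$. To see this, fix $R\geq r$. Consider those edges of $S_V$ that lie in $T_R(V)$ along with the chosen paths from their endpoints to $Y_V'$. Adding these edges and paths to $Y_V'$ raises its excess by exactly the density of the edges, since the paths contribute one edge for each new vertex. The resulting excess is at most $b$, by \eqref{eq:ex} and Lemma \ref{lem:tree}(1). Now let $R\to\infty$.

Thus $S=\bigcup_yS_y$ has $G$-density at most $\varepsilon$, and the family $Y_y=Y_y'\smallsetminus S$ is convex. The module $\bigoplus_y\Fl(Y_y)$ contains all elements of $\bigoplus_y\Fl(T_{r_0}(y))$ that vanish on $S$. These form a submodule of codimension at most $\Delta_{r_0}\varepsilon=\delta/2$.
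\end{proof}

\section{Linear relations between translates}\label{sec:weights}

Fix $V\leq G$ with $b=\bb(V)<\infty$.

\begin{defn}
A \emph{weighting of type $(p,q)$}, where $p\geq0$ and $q\geq1$, is a bounded equivariant random function $m\colon G/V\times\{1,\dots,q\}\to\C^p$ that is independent of $T$. Let $R(m)\subseteq\cH^p$ be the closed span of the spaces $B(y)\otimes m(y,i)$. The \emph{nullity} of $m$ is
\[
k(m)=qb-\dim R(m).
\]
If $p\geq1$, put $W(m)=\{w\in\cH:(0,\dots,0,w)\in R(m)\}$.
\end{defn}

None of these objects depends on $T$. If $m'$ is obtained from $m$ by appending one coordinate, then the projection $R(m')\to R(m)$ has dense image, so
\begin{equation}\label{eq:drop}
k(m')=k(m)-\dim W(m').
\end{equation}
Let $K_r(m)$ be the kernel of the map
\begin{equation}\label{eq:Theta}
\bigoplus_{(y,i)}\Fl(T_r(y))\longrightarrow\Fl(T_r(G))^p,\qquad\theta\longmapsto\sum\theta_{y,i}\otimes m(y,i).
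\end{equation}
The three parts of Lemma \ref{lem:tree} show that $\dim K_r(m)$ increases to $k(m)$. In particular $k(m)\geq0$.

\begin{lem}\label{lem:test}
Let $U\leq G$ with $a=\bb(U)<\infty$, and let $c<\sum_{t\in U\backslash G/V}\bb(U\cap V^t)$. There is a constant $C>0$ such that every weighting $m$, of any type $(p,q)$, satisfies
\[
qc\leq pa+Ck(m).
\]
\end{lem}

\begin{proof}
Put $H_t=U\cap V^t$, the stabiliser of $tV$ in $U$. Choose finitely many double coset representatives $t$, and a number $r_0$, such that $\sum_t\dim_{H_t}\Fl(T_{r_0}(H_t))\geq c$. Let $r=r_0+\max|t|$. For $u\in U$ we have $T_{r_0}(uH_t)\subseteq T_r(U)\cap T_r(utV)$. So
\[
E=\bigoplus_{i\leq q}\ \bigoplus_t\ \bigoplus_{u\in U/H_t}\Fl(T_{r_0}(uH_t))
\]
is a $U$-submodule of the domain of \eqref{eq:Theta}, the summand $(i,t,u)$ being placed in the coordinate $(utV,i)$. It is mapped into $\Fl(T_r(U))^p$. Hence
\[
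\dim_U(E\cap K_r(m))\geq qc-pa .
\]
Elements of $E$ are supported on edges that start in the $r$-neighbourhood of $U$, which consists of at most $\Delta_r$ orbits of $U$. Formula \eqref{eq:dim} therefore gives $\dim_U(E\cap K_r(m))\leq\Delta_r\dim K_r(m)\leq\Delta_rk(m)$.
\end{proof}

We say that a weighting is \emph{generic} if its last coordinate is an i.i.d.\ family of uniform points on the unit circle, independent of the other coordinates. The next lemma adapts a classical observation on matrices of maximal rank in a linear space \cite{Fla}.

\begin{lem}\label{lem:generic}
If $m$ is generic and $\theta\in K_r(m)$, then $[\theta_{y,i}]\in W(m)$ for all $(y,i)$.
\end{lem}

\begin{proof}
Write $m=(m_0,z)$, where $z$ is the last coordinate. Define $A_z\colon K_r(m_0)\to\cH$ by $A_z\theta=\sum z(y,i)[\theta_{y,i}]$. Its image lies in $W(m)$ and its kernel is $K_r(m)$. Let $P$ be the projection onto this kernel.

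Let $\xi$ be an independent i.i.d.\ family of signs. For real $\tau$, the family $z(1+\sqrt{-1}\,\tau\xi)/\sqrt{1+\tau^2}$ has the same law as $z$, jointly with $m_0$ and $T$. So, writing $A'=\sqrt{-1}\,A_{z\xi}$, we have $\rk(A_z+\tau A')=\rk A_z$. As $\tau\to0$,
\[
(A_z+\tau A')(1-P+\tau^{-1}P)\longrightarrow A_z+A'P
\]
in norm. The image of the limit is $\im A_z+A'(\ker A_z)$. By (D3) and (D1), $A_{z\xi}(\ker A_z)\subseteq\overline{\im A_z}$. Almost surely this also holds after changing the sign $\xi(y,i)$. Subtracting the two statements proves the lemma.
\end{proof}

The space $W(m)$ is random, whereas Theorem \ref{thm:forest} requires a fixed one. We therefore bound the span of many independent copies of $W(m)$. This is done by choosing a nearly optimal weighting.

\begin{prop}\label{prop:weights}
Let $U\leq G$ with $a=\bb(U)<\infty$, let $\nu>0$, and suppose that $\sum_{t\in U\backslash G/V}\bb(U\cap V^t)>ab/\nu$. Then there is $\delta>0$ with the following property. For each $n\geq1$ there is a generic weighting $m$, of some type $(p,q)$, such that $k(m)\geq2\delta q$ and
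\[
\dim\overline{W(m^1)+\dots+W(m^n)}\leq\nu+1/n
\]
for independent copies $m^1,\dots,m^n$ of $m$.
\end{prop}

\begin{proof}
For a weighting of type $(p,q)$ put $\Phi(m)=(k(m)+\nu p)/q$. Let $\Phi_0$ be the infimum of $\Phi$ over all weightings. Taking $p=0$ shows that $\Phi_0\leq b$. Apply Lemma \ref{lem:test} with some $c>ab/\nu$. If $\Phi(m)<\Phi_0+\eta$, then $p/q\leq(b+\eta)/\nu$, and so
\[
Ck(m)/q\geq c-a(b+\eta)/\nu .
\]
Hence there are $\eta_0,\delta>0$ such that $\Phi(m)<\Phi_0+\eta_0$ implies $k(m)\geq3\delta q$.

Put $h=1+\dim\cH$ and $\eta=\min\{\eta_0,\delta/(2hn^2)\}$. Choose $m_0$ of type $(p,q)$ with $\Phi(m_0)<\Phi_0+\eta$. Block sums of copies of $m_0$ have the same value of $\Phi$, so we may take $q$ large enough that there is an integer $j$ with $\delta q/(2h)\leq j\leq\delta q/h$. For $1\leq\ell\leq j$, let $m_\ell$ be the generic weighting obtained by appending a new family of random points of the circle to $m_{\ell-1}$. By \eqref{eq:drop},
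\[
k(m_\ell)\geq3\delta q-jh\geq2\delta q .
\]

Take $n$ independent copies $(m_\ell^i)_{\ell}$ of this sequence. Combine them into a weighting $\widehat m_\ell$ of type $(np+\ell,nq)$ as follows. The first $p$ coordinates of the copies go into $n$ separate blocks, while their last $\ell$ coordinates go into one common block. Then $\Phi(\widehat m_0)=\Phi(m_0)$, and for $\ell\geq1$ the space $W(\widehat m_\ell)$ contains every $W(m_\ell^i)$. By \eqref{eq:drop},
\[
\Phi(m_0)-\eta<\Phi(\widehat m_j)=\Phi(m_0)+\frac1{nq}\Big(\nu j-\sum_{\ell=1}^j\dim W(\widehat m_\ell)\Big).
\]
So some $\ell\geq1$ satisfies $\dim W(\widehat m_\ell)\leq\nu+\eta nq/j\leq\nu+1/n$. Take $m=m_\ell$.
\end{proof}

\section{The Strengthened Hanna Neumann inequality}\label{sec:SHNC}

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated treeable group, let $U,V\leq G$ have finite first $L^2$-Betti numbers, and let $\nu>0$. If
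\[
\nu\sum_{t\in U\backslash G/V}\bb(U\cap V^t)>\bb(U)\,\bb(V),
\]
then $G$ has a subgroup $H$ with $0<\bb(H)\leq\nu$.
\end{thm}

\begin{proof}
Put $b=\bb(V)$. Take $\delta$ from Proposition \ref{prop:weights}, and then take $r$ and $(Y_y)$ from Lemma \ref{lem:convex}. These remain fixed throughout.

\setcounter{step}{0}
\begin{step}[A sequence of forests]
Given $n$, let $m$ be the weighting of type $(p,q)$ provided by Proposition \ref{prop:weights}. Apply Proposition \ref{prop:sheaf} with $I=G/V\times\{1,\dots,q\}$, $Y_{(y,i)}=Y_y$ and $N=q\Delta_r$. By Lemma \ref{lem:tree}(3), the module $K$ is the kernel of a map $\bigoplus_I\Fl(Y_y)\to R(m)$. So
\[
\dim K\geq q(b-\delta)-\dim R(m)=k(m)-\delta q\geq\delta q .
\]
Also $K\subseteq K_r(m)$, so $[L]\subseteq W(m)$ by Lemma \ref{lem:generic}. We obtain an invariant random subgraph $X_n\subseteq T_r(G)$ without finite components such that
\begin{equation}\label{eq:Xn}
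\ex(X_n)\geq\frac{\delta^2}{4\Delta_r^3}\qquad\text{and}\qquad\dim\overline{\sum_{i\leq n}[\Fl(X_n^i)]}\leq\nu+\frac1n,
\end{equation}
where the $X_n^i$ are independent copies of $X_n$.
\end{step}

\begin{step}[Passing to the limit]
Pairs of edge sets on $G$ form a compact metrisable space. After passing to a subsequence, $(T,X_n)$ converges in law to an invariant random pair $(T,X)$ with $X\subseteq T_r(G)$. For subgraphs of $N_r(G)$, having a prescribed finite component is a condition on finitely many edges, and so is having a prescribed degree at $1$. Hence $X$ has no finite components, and $\ex(X)>0$.

Fix $d$. On $d$-tuples of chains of range $r$, consider the bounded non-random operator
\[
A(\theta_1,\dots,\theta_d)=\Big(\dv\theta_1,\dots,\dv\theta_d,\sum_i[\theta_i]\Big).
\]
Let $P_n$ be the projection onto the tuples supported on $(X_n^1,\dots,X_n^d)$. Define $P$ in the same way from independent copies $X^1,\dots,X^d$ of $X$. Since there are no finite components,
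\[
\rk(AP_n)=d\,\mathbb P(1\in X_n)+\dim\overline{\sum_{i\leq d}[\Fl(X_n^i)]},
\]
and likewise for $P$. Such a projection is a strongly continuous function of the $d$ graphs. Therefore the moments of the spectral measure of $P_nA^*AP_n$ converge to those of $PA^*AP$. By (D3) and \eqref{eq:Xn},
\[
\dim\overline{\sum_{i\leq d}[\Fl(X^i)]}\leq\nu\qquad\text{for every }d .
\]
\end{step}

\begin{step}[The subgroup]
Let $Q$ be the projection of $\cH$ onto $\overline{[\Fl(X)]}$, and let $W$ be the closure of the image of $\E Q$. This is a non-random invariant subspace. It contains $[\Fl(X)]$ almost surely, since $\langle(\E Q)v,v\rangle=\E\|Qv\|^2$. By the law of large numbers, $W$ lies in the closed span of the spaces $[\Fl(X^i)]$, $i\geq1$. So $\dim W\leq\nu$ by (D2). Theorem \ref{thm:forest} now provides $H$.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If the inequality failed, it would still fail with $\mu(G)$ replaced by some $\nu$ with $0<\nu<\mu(G)$. This contradicts Theorem \ref{thm:main}.

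Conversely, suppose that the inequality holds with a constant $\mu'$ in place of $\mu(G)$. Take $U=V=H$ with $0<\bb(H)<\infty$, and keep only the term $t=1$. This gives $\mu'\leq\bb(H)$. Such subgroups exist, since a non-amenable treeable group has positive first $L^2$-Betti number \cite{Gab02}. So $\mu'\leq\mu(G)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
It suffices to bound each finite partial sum, so we may assume that $G$ is finitely generated. We may also assume that it is non-elementary. Then $G$ is either virtually free or a lattice in $\mathrm{PSL}_2(\mathbb R)$, and so it is measure equivalent to a free group.

An infinitely generated subgroup of $G$ is a free product of infinitely many non-trivial cyclic groups, so its first $L^2$-Betti number is infinite. A finitely generated subgroup $H$ has $\bb(H)=\rchi(H)$. This is $0$ if $H$ is elementary, and at least $1/42$ otherwise, by the classical bound on Euler characteristics of hyperbolic $2$-orbifolds \cite{Sie}. Thus $\mu(G)\geq1/42$. The groups $U\cap V^t$ are finitely generated \cite{Gre}, and Theorem \ref{A} gives the inequality.

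Equality holds when $G$ is the $(2,3,7)$ triangle group and $U=V$ is the fundamental group of the Klein quartic: both sides equal $168\cdot4=42\cdot4^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cc}]
Torsion-free hyperbolic groups satisfy the strong Atiyah conjecture, by Bunina, Miasnikov and Muliarchyk \cite[Theorem A]{BMM}. For a torsion-free group, the conjecture passes to subgroups and makes their $L^2$-Betti numbers dimensions over a division ring \cite[Chapter 10]{Luc}. So no subgroup of $G$ has $0<\bb(H)<1$. Apply Theorem \ref{thm:main} with $\nu$ increasing to $1$.
\end{proof}

\end{document}
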